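\documentclass[12pt]{amsart}
\usepackage{latexsym,amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\def\K{K\"ahler }
\def\Ric{\operatorname{Ric}}
\def\p{\partial}
\def\e{\epsilon}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\wt{\widetilde}
\def\ddb{\sqrt{-1}\partial\bar\partial}

\begin{document}

\title[Positive Ricci curvature and holomorphic convexity]{A complete K\"ahler surface of positive Ricci curvature which is not holomorphically convex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a complete \K surface with positive Ricci curvature which is not holomorphically convex and has no plurisubharmonic exhaustion. This answers a question of Greene and Wu negatively in complex dimension two, and hence in every dimension $n\geq2$. The surface is a smoothing of a toric orbifold with positive Ricci curvature which contains an infinite chain of rational curves.
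\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a complete noncompact \K manifold. The holomorphic hull of a compact set $K\subset M$ is
\begin{equation}
\widehat K=\{x\in M: |f(x)|\leq \sup_K|f| \text{ for all } f\in\mathcal O(M)\},
\end{equation}
and $M$ is holomorphically convex if all such hulls are compact. Greene and Wu \cite{GW76} proved that $M$ is Stein when $g$ has positive sectional curvature. If only the Ricci curvature is positive then $M$ may contain compact curves, as $\mathbb P^1\times\C$ does. It is a question going back to Greene and Wu whether $M$ must still be holomorphically convex (see \cite{GW77,Wu83}). This is true for $n=1$. Here we show that it already fails for $n=2$.

Much is known under stronger curvature conditions. Ni and Tam \cite{NT03} studied Steinness under nonnegative bisectional curvature. Recently Datar, Pingali and Seshadri \cite{DPS26} obtained uniformization for surfaces of positive sectional curvature, and a proof that positive bisectional curvature forces $M\cong\C^n$ has been given in \cite{OAI26}. For positive Ricci curvature, Mok \cite{Mok90} proved that $M$ is quasi-projective under additional conditions on curvature decay, volume growth and the total Ricci curvature. On the other hand, nonnegative Ricci curvature does not imply holomorphic convexity: some of the Ricci flat surfaces of Anderson, Kronheimer and LeBrun \cite{AKL89} contain an infinite connected chain of compact curves. The canonical bundle is trivial on these curves, so those surfaces carry no \K metric with $\Ric>0$. We know of no earlier counterexample with $\Ric>0$ in dimension two.

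Our main result is the following.

\begin{thm}\label{mainthm}
There exist a complete noncompact \K surface $(M,g)$ with $\Ric(g)>0$, a compact set $K\subset M$, and compact connected holomorphic curves with boundary $S_k\subset M$, $k\geq0$, such that
\begin{enumerate}
\item $\emptyset\neq\p S_k\subset K$ for all $k$;
\item $\bigcup_kS_k$ is not relatively compact in $M$.
\end{enumerate}
In particular $\widehat K$ is not compact, and $M$ has no plurisubharmonic exhaustion function.
\end{thm}

\begin{rem}
The last sentence follows from (1), (2) and the maximum principle. Taking the product of $M$ with $n-2$ copies of the cigar metric on $\C$ gives an example in each dimension $n\geq 2$.
\end{rem}

We first construct a singular example. Given integers $n_0<n_1<\cdots$, define $u_*=(-1,0)$, $u_0=(0,1)$ and inductively
\begin{equation}\label{fan}
u_k=(a_k,b_k),\qquad h_k=n_kb_k-a_k,\qquad u_{k+1}=u_k+h_k(n_k,1).
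\end{equation}
Each $u_k$ is primitive, because $u_{k+1}$ is the image of $u_k$ under an element of $SL(2,\Z)$. Moreover $h_0=n_0$ and
\begin{equation}\label{hk}
h_{k+1}=h_k+(n_{k+1}-n_k)b_{k+1}.
\end{equation}

\begin{thm}\label{orbifold}
If the $n_k$ increase fast enough, then there is a complete toric \K orbifold $(Y,\omega)$ with $\Ric(\omega)>0$ whose moment polygon has consecutive edges with inward normals $u_*,u_0,u_1,u_2,\ldots$.
\end{thm}

The compact edges give an infinite chain of rational curves $D_0,D_1,\ldots$ in $Y$. By \eqref{fan}, the points $D_k\cap D_{k+1}$ are Wahl singularities \cite{Wahl81,KSB88}. We obtain $M$ by smoothing them one at a time. This destroys the compact curves, but leaves the curves $S_k$ in their place. In this respect $M$ resembles Forn\ae ss' increasing unions of Stein manifolds \cite{For76}.

All of our gluing is local. We use slowly varying families of \K cones, which is similar in spirit to the Riemannian construction of Colding and Naber \cite{CN13}. The singular points are smoothed by inserting quotients of Gibbons--Hawking spaces, as in \cite{Suv12,Spo14,BR15}. The accompanying change of complex structure is a mutation in the sense of \cite{Ilt12,GHK15}, which in our situation can be given compact support.

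In \S2 we prove two gluing lemmas for toric metrics of positive Ricci curvature. In \S3 we give the local model for the smoothing. Theorems \ref{orbifold} and \ref{mainthm} are proved in \S4 and \S5 respectively.

\section{Toric metrics of positive Ricci curvature}

We recall some facts from \cite{Gui94,Abr01,ACGT04}. Let $P\subset\R^2$ be a convex polygon, possibly unbounded. Each edge is labelled by an inward normal $u$, and $\ell$ denotes the affine function which vanishes on the edge and has $d\ell=u$. A \emph{potential} on a region of $P$ is a function $G$ with positive Hessian in the interior and along the edges, such that $G-\sum\ell\log\ell$ is smooth near each point. The sum is over the edges through that point. Equivalently, $H=(D^2G)^{-1}$ is smooth up to the boundary, is positive in the interior and along the edges, and satisfies $H(u,\cdot)=0$ and $dH(u,u)=u$ on each edge. We identify potentials which differ by an affine function.

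For arbitrary real labels, a potential defines locally a smooth torus invariant \K metric on $\C^2$. If the labels are primitive in $\Z^2$, it defines a toric orbifold which is singular only over the vertices. This orbifold has meromorphic coordinates $(z,w)$ with
$$(\log|z|^2,\log|w|^2)=\nabla G,$$
which vanish to orders $a$ and $b$ along the divisor with label $(a,b)$. Off these divisors $\omega=\ddb\varphi$, where $\varphi$ is the Legendre transform of $G$. Near any point, $\varphi$ is smooth modulo a linear combination of $\log|z|$ and $\log|w|$.

Let
\begin{equation}
q=\operatorname{div}H,\qquad q_i=\sum_j\p_jH_{ij}.
\end{equation}
The Ricci potential $\log\det D^2G$ has gradient $-q$ in the coordinates $\nabla G$. Hence \emph{the eigenvalues of the Ricci tensor are those of the Jacobian matrix $-Dq$}, also at the boundary by continuity. So $\Ric>0$ if and only if $-Dq$ has positive trace and determinant. This condition is open in the $C^4$ topology on $G-\sum \ell\log\ell$. Two sufficiently close potentials with $\Ric>0$ may therefore be joined by a cutoff function.

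Now let $P$ be a quadrant, with the affine functions $\ell=(\ell_1,\ell_2)$ of its edges as coordinates. Given $\xi=(\xi_1,\xi_2)$ with $\xi_i>0$, put
$$R=\xi_1\ell_1+\xi_2\ell_2,\qquad s=\log R,\qquad \eta=\xi_1\ell_1/R,\qquad v=(1/\xi_1,-1/\xi_2).$$
An \emph{annulus} is a set $s_0\leq s\leq s_1$, and a \emph{dilate} of $G$ is a potential $\lambda G(\ell/\lambda)$. Following \cite{Cal79}, we say $G$ is of \emph{Calabi type} if
$$G=g(R)+Rk(\eta),\qquad g''(R)=\frac1{c(s)R},\qquad k''(\eta)=\frac1{\Theta(\eta)}.$$
The boundary conditions are $\Theta(0)=\Theta(1)=0$, $\Theta'(0)=\xi_1$ and $\Theta'(1)=-\xi_2$. With $A=2c+c'$ we have
\begin{equation}\label{calabi}
H=\frac cR\,\ell\otimes\ell+R\Theta\,v\otimes v,\qquad q=\frac AR\,\ell+\Theta'v .
\end{equation}
The eigenvalues of $-Dq$ are $-A'/R$ and $-(\Theta''+A)/R$. Thus
\begin{equation}\label{calabipos}
\Ric>0\quad\Longleftrightarrow\quad A'<0\ \text{ and }\ \Theta''+A<0 .
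\end{equation}

When $c\equiv1$ we call $(\xi,\Theta)$ a \emph{cone}, and we call it \emph{positive} if $\Theta''<-2$. Any other constant $c$ gives the cone $(\xi/c,\Theta/c)$. On a positive cone the function $B=\Theta'+2\eta$ decreases from $\xi_1$ to $2-\xi_2$ and has mean value $1$. It follows that positive cones with a given $\xi$ exist exactly when $\xi_1,\xi_2>1$. By \eqref{calabi},
\begin{equation}\label{coneq}
q=\Big(\frac B{\xi_1},\frac{2-B}{\xi_2}\Big),\qquad \langle\xi,q\rangle=2 .
\end{equation}

\begin{defn}
A \emph{collar} is a potential of Calabi type on an annulus $s_0\leq s\leq s_1$ with $\Ric>0$ and $c'<0$, together with a constant $c_*$ such that $2c(s_1)<2c_*<A(s_0)$. Its \emph{Reeb vector} is $\xi/c_*$.
\end{defn}

By \eqref{calabipos}, the cone $(\xi/c_*,\Theta/c_*)$ of a collar is positive. For example, the Fubini--Study metric has
\begin{equation}\label{FS}
\xi=(1,1),\qquad \Theta=\eta(1-\eta),\qquad c=1-R .
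\end{equation}
For small $\delta$ it is a collar on $\delta\leq R\leq2\delta$, with Reeb vector close to $(1,1)$.

Our first lemma joins two collars.

\begin{lma}\label{neck}
Suppose two collars in the same labelled quadrant have Reeb vectors $\xi$ and $\hat\xi$ with
\begin{equation}\label{reebcond}
\xi_2<\tfrac32,\qquad \hat\xi_2<\tfrac32,\qquad \hat\xi_1\geq3\xi_1 .
\end{equation}
Then there is a potential with $\Ric>0$ on the region between the inner boundary of the first collar and the outer boundary of a dilate of the second, which agrees with these near the two boundaries. The dilation factor can be taken arbitrarily large.
\end{lma}

\begin{proof}
Join the cones of the two collars by the linear path $(\xi_\lambda,\Theta_\lambda)$, $0\leq\lambda\leq1$, of positive cones. Let $q_\lambda$ be given by \eqref{coneq}. We first check that
\begin{equation}\label{monotone}
\langle\dot\xi_\lambda,q_\lambda\rangle>0 .
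\end{equation}
Since $B$ is monotone, it suffices to check this at $\eta=0$ and $\eta=1$. Up to positive factors, the two values are
$$\xi_{\lambda,2}\,\dot\xi_1+(2-\xi_{\lambda,1})\,\dot\xi_2\qquad\text{and}\qquad(2-\xi_{\lambda,2})\,\dot\xi_1+\xi_{\lambda,1}\,\dot\xi_2 .$$
These do not depend on $\lambda$. They are positive at $\lambda=0$ because $\dot\xi_1\geq2\xi_1$ and $|\dot\xi_2|<1/2$.

Call a path \emph{radial} if it has the form $(\xi/c_\lambda,\Theta/c_\lambda)$ with $\dot c_\lambda<0$. Radial paths satisfy \eqref{monotone}, and \eqref{monotone} is open and convex in $\dot\xi$. We may therefore modify our path so that it is radial near both ends.

Let $N_\lambda$ be a smooth path of positive linear forms on the quadrant, equal near the ends to the functions $R$ of the two collars. Write the potentials of the cones as
$$G_\lambda=\langle\xi_\lambda,\ell\rangle\log N_\lambda+g_\lambda(\ell),$$
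where $g_\lambda$ is homogeneous of degree one. We can arrange that $g_\lambda$ is independent of $\lambda$ near each end. Choose $\Xi$ with $\dot\Xi=\xi_\lambda$. For small $\e>0$ define $s(\ell)$ implicitly by $s=\log N_{\e s}(\ell)$, and set
\begin{equation}
G=\e^{-1}\langle\Xi(\e s),\ell\rangle+g_{\e s}(\ell),\qquad 0\leq\e s\leq1 .
\end{equation}
Fix $\lambda_0=\e s_0$ and dilate a neighborhood of $\{s=s_0\}$ to unit size. After subtracting a linear function and $\sum\ell_i\log\ell_i$, the potential depends smoothly on $(\e,\lambda_0)$, and at $\e=0$ it is $G_{\lambda_0}$. Hence $q$ is a smooth function of $(\e,\e s,\ell/|\ell|)$ which reduces to $q_\lambda$ at $\e=0$. With $R$, $v$, $B$ those of the cone at $\lambda=\e s$, this gives
$$Dq\cdot\ell=\e\,\p_\lambda q_\lambda+O(\e^2),\qquad R\,Dq\cdot v=B'v+O(\e).$$
By \eqref{coneq} we have $\langle\xi,\p_\lambda q\rangle=-\langle\dot\xi,q\rangle$. Therefore
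$$R\operatorname{tr}(-Dq)=-B'+O(\e),\qquad R^2\det(-Dq)=-\e B'\langle\dot\xi,q\rangle+O(\e^2),$$
and $\Ric>0$ for small $\e$.

Near its two ends, $G$ is of Calabi type with the functions $R$ and $\Theta$ of the corresponding collar. At the ends $c=c_*+O(\e)$ and $0<-c'=O(\e)$. It remains to join the functions $c$. In terms of $y=-c'>0$, the condition $A'<0$ reads $(\log y)'>-2$. So $y$ may increase at any rate, and may decrease at any exponential rate less than $2$. It follows that a germ $(c_0,y_0)$ can be joined to a translate of a germ $(c_1,y_1)$ whenever
$$c_1<c_0-y_0/2=A_0/2 .$$
For small $\e$, the inequalities $2c(s_1)<2c_*<A(s_0)$ allow us to do this at both ends. The condition $\Theta''+A<0$ persists because $A$ decreases. Finally, the dilation factor tends to infinity as $\e\to0$.
\end{proof}

The next lemma increases the cone angle along an edge by a prescribed factor.

\begin{lma}\label{wall}
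Let $G$ be a potential with $\Ric>0$ on a compact region $\Omega$. Suppose $\Omega$ meets an edge $E$ with label $\Lambda u$, $\Lambda>1$, in a segment containing no vertex. Suppose also that $\Omega$ contains two disjoint annuli, each in a quadrant with first edge $E$, on which $G$ is of Calabi type, and that the two forms $dR$ are parallel. Then there is a potential $\wt G$ on $\Omega$ with $\Ric>0$ such that
\begin{enumerate}
\item the label of $E$ for $\wt G$ is $u$;
\item $\wt G=G$ outside an arbitrarily small neighborhood of $E$;
\item on each annulus, $\wt G$ is of Calabi type with the same $R$ and $c$.
\end{enumerate}
\end{lma}

\begin{proof}
Choose affine coordinates $(\ell,m)$ with $E=\{\ell=0\}$ and $d\ell=\Lambda u$, and write $G=\ell\log\ell+S$. Let $\varrho\,d\ell+dm$ be the common direction of the forms $dR$. Define a positive function $\sigma$ on $E$ by
\begin{equation}\label{sigma}
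\log\sigma=\varrho S_m-S_\ell .
\end{equation}
For a potential of Calabi type, $\nabla G$ moves parallel to $dR$ along each ray from the vertex of the quadrant. Letting the ray tend to $E$, we see that $\sigma/\ell_2$ is constant on the part of $E$ in each annulus. Extend $\sigma$ smoothly to a neighborhood of $E$ so that it is a constant multiple of $\ell_2$ on each annulus.

Let
$$W(r)=r+2(\Lambda-1)(\sqrt{1+r}-1).$$
Then $W'(0)=\Lambda$ and $-W''\asymp(1+r)^{-3/2}$. Choose $\gamma$ with $\gamma''=1/W-1/r$ and $\gamma'(\infty)=0$. Then $\gamma=O(r^{1/2})$ at infinity, and $\gamma-(\Lambda^{-1}-1)r\log r$ is smooth at $0$. Put $\delta=\e\sigma$, $r=\ell/\delta$ and
\begin{equation}
\wt G=G+\chi\Big(\frac{\ell}{\vartheta\sigma}\Big)\,\delta\gamma(r).
\end{equation}
Here $\chi=1$ on $[0,1]$, $\chi=0$ on $[2,\infty)$, and $\e\ll\vartheta\ll1$. Properties (1) and (2) are clear. So is (3), since $\wt G-G$ is homogeneous of degree one on each annulus. For fixed $\vartheta$, we have $\wt G\to G$ smoothly on $\{\ell\geq\vartheta\sigma\}$ as $\e\to0$. It thus suffices to consider $\ell\leq\vartheta\sigma$, where we use
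\begin{equation}\label{hess}
D^2(\delta\gamma)=\delta^{-1}\gamma''\,(d\ell-\ell\,d\log\sigma)^2+(\gamma-r\gamma')D^2\delta .
\end{equation}
On $E$ we have $q_1\equiv1$, so $-Dq$ is triangular there and
\begin{equation}\label{edgepos}
-\p_\ell q_1>0,\qquad-\p_mq_2>0\qquad\text{on }E .
\end{equation}

{\bf Case 1: $r\geq r_0$, where $r_0$ is large.} Put $e=r^{-1/2}$. In this case all $O(\cdot)$ estimates are uniform in $\e$, and remain true after applying $\ell\p_\ell$ and $\p_m$ repeatedly. By \eqref{hess},
$$\wt G_{\ell\ell}=\frac1{\delta W}+S_{\ell\ell}+O(e),\quad \wt G_{\ell m}=S_{\ell m}+O(e),\quad \wt G_{mm}=S_{mm}+O(\ell e),$$
and $\delta W=\ell(1+O(e))$. So $D^2\wt G>0$, and inverting gives
$$\wt H_{\ell\ell}=H_{\ell\ell}+(\delta W-\ell)+O(\ell^2e),\quad \wt H_{\ell m}=H_{\ell m}+O(\ell e),\quad\wt H_{mm}=H_{mm}+O(\ell e).$$
Hence
$$\wt q_1=q_1+W'(r)-1+O(\ell e),\qquad \wt q_2=q_2+O(e).$$
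Note that $-W''/\delta\asymp e/\ell$. By \eqref{edgepos}, if $\vartheta$ and $1/r_0$ are small then
$$-\p_\ell\wt q_1\geq c_0(1+e/\ell),\qquad-\p_m\wt q_2\geq c_0$$
for some $c_0>0$. On the other hand,
$$\p_m\wt q_1=O(\ell+e),\qquad\p_\ell\wt q_2=O(1+e/\ell).$$
Thus $-D\wt q$ has positive trace and determinant once $\vartheta$ and $1/r_0$ are small enough. We fix such $\vartheta$ and $r_0$.

{\bf Case 2: $0\leq r\leq r_0$.} We use $(r,m)$ as coordinates. All error terms are now smooth functions of $(\e,r,m)$, and $S$ and $\sigma$ may be evaluated on $E$. By \eqref{hess},
$$\wt G_{\ell\ell}=\frac1{\delta W}+O(1),\quad\wt G_{\ell m}=S_{\ell m}+\frac{\sigma_m}\sigma\Big(1-\frac rW\Big)+O(\e),\quad\wt G_{mm}=S_{mm}+O(\e).$$
So again $D^2\wt G>0$, and
$$\wt H_{\ell\ell}=\delta W+O(\e^2),\qquad \wt H_{mm}=\frac1{S_{mm}}+O(\e),$$
$$\wt H_{\ell m}=-\frac{\delta WS_{\ell m}+(\delta W-\ell)\sigma_m/\sigma}{S_{mm}}+O(\e^2).$$
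By \eqref{sigma} we have $S_{\ell m}+\sigma_m/\sigma=\varrho S_{mm}$. Taking the divergence, we get
$$\wt q_1=W'(r)+O(\e),\qquad\wt q_2=q_2(0,m)-\varrho\,(W'(r)-1)+O(\e).$$
The Jacobian determinant of $\wt q$ with respect to $(r,m)$ is $W''\p_mq_2+O(\e)$, which is positive by \eqref{edgepos}. The change of variables to $(\ell,m)$ preserves orientation, so $\det(-D\wt q)>0$. Also $\operatorname{tr}(-D\wt q)=-W''/\delta+O(1)>0$. This completes the proof.
\end{proof}

\section{A local smoothing result}

For an integer $h\geq2$ and $t\geq0$, let
$$V_t=\{x_1x_2=\zeta^h+t\}\subset\C^3 .$$
We identify $V_0$ with $\C^2/\Z_h$ by $(x_1,x_2,\zeta)=(y_1^h,y_2^h,y_1y_2)$. As $t\to0$, $V_t$ converges smoothly to $V_0$ away from the origin.

We recall the Gibbons--Hawking metric on $V_t$ \cite{GH78,Hit79}. Let $\zeta_1,\ldots,\zeta_h$ be the roots of $\zeta^h+t$. Define $\tau$ and $r_i=(\tau^2+|\zeta-\zeta_i|^2)^{1/2}$ on $V_t$ by
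$$|x_1|^2=\prod_i(r_i+\tau),\qquad|x_2|^2=\prod_i(r_i-\tau).$$
For $t>0$, the function $U_t=\frac2h\sum r_i$ is smooth and $\omega_t=\ddb U_t$ is a Ricci flat ALE metric. To see that this is the potential, note that the Legendre transform of $\sum r_i$ in the variable $\log|x_1|^2$ is $\sum(r_i-\tau\log(r_i+\tau))$, which is harmonic in $(\tau,\zeta)$. We have $U_0=|y|^2$, and $U_t\to U_0$ smoothly away from the origin.

\begin{lma}\label{model}
Let $\Gamma$ be a finite group of diagonal unitary maps of $\C^3$ which preserves $V_1$. There is $\rho_0>0$ such that for all small $t>0$ there is a $\Gamma$-invariant function $\Psi_t$ on $\{U_t\leq\rho_0\}\subset V_t$ with the following properties: $\ddb\Psi_t$ is a \K metric with $\Ric>0$, and $\Psi_t\to|y|^2-|y|^4$ smoothly away from the origin as $t\to0$.
\end{lma}

\begin{proof}
Let $\Delta=\operatorname{tr}_{\omega_1}\ddb$ on $V_1$, and put $r=U_1^{1/2}$. The function $U_1$ and the complex structure approach those of $V_0$ with relative error $O(r^{-2})$. Since $\Delta|y|^4=6|y|^2$ on $V_0$, we get $\Delta(U_1^2)-6U_1=O(1)$, with corresponding bounds on all derivatives.

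On an ALE manifold, the Laplacian between weighted H\"older spaces is surjective for every positive nonintegral growth rate (see \cite{Bar86}). So there is $Q_1=U_1^2+O(r^{5/2})$ with $\Delta Q_1=6U_1$. By averaging, we may take $Q_1$ to be $\Gamma$-invariant. Rescaling gives functions $Q_t$ on $V_t$ with
$$\Delta_{\omega_t}Q_t=6U_t,\qquad|\nabla^jQ_t|\leq C_jU_t^{2-j/2},$$
and $Q_t\to|y|^4$ away from the origin.

Let $\Psi_t=U_t-Q_t$. Where $U_t$ is small, $\ddb\Psi_t$ is positive, and its Ricci form is
$$-\ddb\log\frac{(\omega_t-\ddb Q_t)^2}{\omega_t^2}=\ddb\,\Delta_{\omega_t}Q_t+O(U_t)=6\omega_t+O(U_t),$$
uniformly in $t$. The lemma follows.
\end{proof}

We also need to bring a given metric into this form.

\begin{lma}\label{jet}
Let $\Phi=|y|^2+O(|y|^4)$ be a smooth \K potential near $0\in\C^2$ with $\Ric>0$, invariant under a finite unitary group. Then $\Phi$ can be changed in an arbitrarily small ball, keeping the invariance and $\Ric>0$, so that it equals $|y|^2-|y|^4$ near $0$.
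\end{lma}

\begin{proof}
Given $L$ large, choose a radial cutoff function $\chi$ which equals $1$ near $0$, is supported in $|y|\leq e^{-L}$, and satisfies $|y|^j|\nabla^j\chi|\leq C/L$ for $1\leq j\leq4$. Consider
$$(1-\chi)\Phi+\chi\,(|y|^2-|y|^4).$$
On the support of $\chi$, its Ricci form is within $O(1/L)$ of a convex combination of the Ricci forms at $0$ of $\Phi$ and of $|y|^2-|y|^4$. Both of these are positive.
\end{proof}

\section{Proof of Theorem \ref{orbifold}}

We build the polygon and its potential out of compact blocks, one for each vertex between $u_k$ and $u_{k+1}$. The edges $u_*$ and $u_k$ will not meet in the final polygon when $k\geq1$, but their lines still determine a labelled quadrant, which we denote by $(u_*,u_k)$.

\begin{claim}\label{block}
Suppose $h_k\geq3b_k$. Then there is a potential with $\Ric>0$ on a compact region of a polygon with consecutive labels $u_*,u_k,u_{k+1}$, with the following properties.
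\begin{enumerate}
\item The region contains the vertex between $u_k$ and $u_{k+1}$, and no other vertex.
\item It begins with a collar in the quadrant $(u_*,u_k)$ whose Reeb vector satisfies $\xi_1\geq h_k/2$ and $\xi_2<3/2$.
\item It ends with a collar in the quadrant $(u_*,u_{k+1})$ whose Reeb vector satisfies $\xi_2<3/2$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim \ref{block}]
We first work with a multiple $\Lambda u_*$ in place of $u_*$, and correct this label at the end.

{\it Step 1: a K\"ahler--Einstein piece.} We use the orthotoric metrics of \cite{ACG06}; the Einstein ones below also appear in \cite{MS05}. For small $\kappa>0$ let $E(x)=x(x-1)(1-\kappa x)$. On
$$0\leq\beta\leq1<\alpha_0\leq\alpha\leq\frac1{2\kappa}$$
take $\mu=(\alpha+\beta,\alpha\beta)$ as affine coordinates. Put $F_1=E(\alpha)-E(\alpha_0)$ and $F_2=-E(\beta)$. Then
\begin{equation}\label{ortho}
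(\alpha-\beta)\Big(\frac{d\alpha^2}{F_1}+\frac{d\beta^2}{F_2}\Big)
\end{equation}
is a Hessian in $\mu$, and
\begin{align*}
H&=\frac{F_1\,(1,\beta)\otimes(1,\beta)+F_2\,(1,\alpha)\otimes(1,\alpha)}{\alpha-\beta},\\
q&=\frac{E'(\alpha)(1,\beta)-E'(\beta)(1,\alpha)}{\alpha-\beta}=(2+2\kappa,\,1)-3\kappa\mu .
\end{align*}
So $-Dq=3\kappa I$. The boundary conditions hold on the edges $\beta=1$, $\alpha=\alpha_0$ and $\beta=0$ for the affine functions
$$\frac{(\alpha-1)(1-\beta)}{1-\kappa},\qquad\frac{(\alpha-\alpha_0)(\alpha_0-\beta)}{E'(\alpha_0)},\qquad\alpha\beta .$$
Their differentials $v_1,v_2,v_3$ satisfy
$$v_2=\nu v_1+\lambda v_3,\qquad\nu=\frac{\alpha_0(1-\kappa)}{E'(\alpha_0)},\qquad\lambda=\frac{\alpha_0-1}{E'(\alpha_0)} .$$
At $\kappa=0$ we have $\lambda=(\alpha_0-1)/(2\alpha_0-1)$ and $\nu=1-\lambda$. By hypothesis $b_k/b_{k+1}\leq1/4$. So by the implicit function theorem we may choose $\alpha_0=\alpha_0(\kappa)$, with a limit as $\kappa\to0$, such that $\lambda=b_k/b_{k+1}$.

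Make the linear change of coordinates which takes $v_2$ to $u_k$ and $v_3$ to $u_{k+1}$. By \eqref{fan},
$$u_k-\lambda u_{k+1}=\frac{h_k^2}{b_{k+1}}u_*,\qquad1-\lambda=\frac{h_k}{b_{k+1}} .$$
Hence $v_1=\Lambda u_*$, where $\Lambda\to h_k$ as $\kappa\to0$.

Now dilate by the factor $\kappa$ in the quadrant $(\Lambda u_*,u_{k+1})$. In the variables $R=\kappa\alpha$ and $\eta=1-\beta$, the metric \eqref{ortho} converges smoothly to
$$\frac{dR^2}{R(1-R)}+\frac{R\,d\eta^2}{\eta(1-\eta)}$$
on compact annuli in $0<R\leq 1/2$. This is the Fubini--Study metric \eqref{FS}. For small $\kappa$ we may thus use a cutoff function to end the piece with a Fubini--Study collar whose Reeb vector is close to $(1,1)$. We fix such a $\kappa$, with $\Lambda>3h_k/4$.

{\it Step 2: the inner collar.} In the quadrant $(\Lambda u_*,u_k)$ put $R=\ell_1+\ell_2$. Near the vertex our potential is $G_0+S$, where $G_0=\sum\ell_i\log\ell_i$ is flat and $S=O(R^2)$ is smooth. Let $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. For small $\rho$ we replace the potential by
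\begin{equation}\label{inner}
G_0+\chi(R/\rho^3)\,S+\big(1-\chi(R/\rho)\big)\,\rho R^{3/2}.
\end{equation}
Let $L$ be the linearization at $G_0$ of the Ricci endomorphism. For small $R$ we have $L(S)\geq c_0>0$, and $L(R^{3/2})\geq c_0R^{-1/2}$ by \eqref{calabipos}. On $R\leq2\rho$, the nonlinear terms in the Ricci endomorphism of \eqref{inner} are
$$O\big((R+\rho R^{1/2})^2/R\big)=o(1+\rho R^{-1/2}).$$
On $R\leq2\rho^3$ the term $\rho L(R^{3/2})$ dominates all others, and on $\rho\leq R\leq2\rho$ the term $L(S)$ does. In between, both terms are positive. So $\Ric>0$ for small $\rho$.

On $R\leq\rho^3$, the potential \eqref{inner} is of Calabi type with $\xi=(1,1)$ and $c=(1+\frac34\rho R^{1/2})^{-1}$. Here $c<1$, while $A\to2$ as $R\to0$. So this region contains a collar with Reeb vector close to $(1,1)$. We discard everything inside this collar. On the collar,
\begin{equation}\label{direction}
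dR=\Lambda u_*+u_k=(1+\nu)\Lambda u_*+\lambda u_{k+1},\qquad\frac{1+\nu}\lambda\geq4 .
\end{equation}

{\it Step 3: turning the outer Reeb vector.} In the quadrant $(\Lambda u_*,u_{k+1})$, choose a positive cone $(\hat\xi,\Theta)$ with $\hat\xi_2$ close to $1$ and $\hat\xi_1/\hat\xi_2=(1+\nu)/\lambda$. For small $\delta$, the function $c=1-\delta s$ on $0\leq s\leq3$ then defines a potential of Calabi type with $\Ric>0$. It is a collar on both $[0,1]$ and $[2,3]$. By \eqref{direction}, Lemma \ref{neck} joins the Fubini--Study collar of Step 1 to a dilate of the collar on $[0,1]$. We continue the metric up to $s=3$, and take the collar on $[2,3]$ as the outer collar.

{\it Step 4: correcting the label.} By \eqref{direction}, the forms $dR$ on the inner and outer collars are parallel. Apply Lemma \ref{wall} to the edge $\Lambda u_*$. Its label becomes $u_*$. The two collars remain collars, since $R$ and $c$ are unchanged. In the new coordinates, the first components of their Reeb vectors are multiplied by $\Lambda$ and the second components are unchanged. This gives (1)--(3).
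\end{proof}

\begin{proof}[Proof of Theorem \ref{orbifold}]
Start with the Fubini--Study metric near the vertex of the quadrant $(u_*,u_0)$, ending with a collar whose Reeb vector is close to $(1,1)$.

Suppose the metric has been constructed up to a collar in the quadrant $(u_*,u_k)$, with Reeb vector $\xi$ and $\xi_2<3/2$. By \eqref{fan} we can choose $n_k$, larger than its predecessors, so that $h_k\geq\max\{3b_k,6\xi_1\}$. Then \eqref{reebcond} holds for this collar and the inner collar of the block in Claim \ref{block}. Lemma \ref{neck} joins it to a dilate of that block. The metric now ends with a collar in $(u_*,u_{k+1})$, and the induction continues.

Let $\mathcal A_k$ be the annulus $1\leq s\leq2$ from Step 3 in the $k$-th block. It is not changed at later steps. We choose the dilations so large that the $\mathcal A_k$ tend to infinity in $\R^2$, and that the two boundaries of $\mathcal A_k$ are at distance at least $1$ in the metric. The pieces then fill out a closed convex polygon $P$ with labels $u_*,u_0,u_1,\ldots$, and define a toric \K orbifold $Y$ with $\Ric>0$. The $\mathcal A_k$ are disjoint, and each separates a compact set from infinity. Hence $Y$ is complete.
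\end{proof}

\section{Proof of Main Theorem \ref{mainthm}}

Let $D_*,D_0,D_1,\ldots$ be the toric divisors of $Y$. The point $o=D_*\cap D_0$ is smooth, and the singular points are $p_k=D_k\cap D_{k+1}$. Put
$$Z_k=\bigcup_{j\geq k+1}D_j,\qquad\theta_k=w^{n_k}/z .$$
By \eqref{fan}, $\theta_k$ vanishes to order $h_k$ along both $D_k$ and $D_{k+1}$. For $j\geq k+2$, \eqref{fan} and \eqref{hk} give
\begin{equation}\label{order}
\operatorname{ord}_{D_j}(1/\theta_k)=-h_k+\sum_{k<i<j}h_i(n_i-n_k)\geq h_{k+1}-h_k\geq2 .
\end{equation}
This inequality is what allows the smoothing of $p_k$ to have compact support.

We now describe $Y$ near $p_k$, writing $h=h_k$, $n=n_k$ and $\theta=\theta_k$. Let $(y_1,y_2)$ be the toric coordinates on the local uniformizing cover, so that $D_k=\{y_1=0\}$ and $D_{k+1}=\{y_2=0\}$. The lattice spanned by $u_k$ and $(n,1)$ contains $u_{k+1}$ and has index $h$ in $\Z^2$. It exhibits a neighborhood of $p_k$ as $V_0/\Gamma$, where
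$$\theta=\zeta^h=x_1x_2$$
and $\Gamma\cong\Z_h$ acts diagonally, preserving $\theta$. The group $\Gamma$ acts faithfully on each of $x_1$, $x_2$ and $\zeta$, because $u_k$, $u_{k+1}$ and the character $\theta$ are primitive. Hence it acts freely on $V_t$ for $t>0$. Finally, the $\C^*$ action
\begin{equation}\label{action}
a\cdot(z,w)=(a^nz,aw)
\end{equation}
preserves $\theta$, and near $p_k$ it is given by $(x_1,x_2,\zeta)\mapsto(x_1/a,\,ax_2,\,\zeta)$.

Fix a small closed bidisc $K$ around $o$. We construct inductively \K orbifolds $(Y_k,\omega_k)$ with $\Ric>0$, starting with $Y_0=Y$, for which the following statement holds.

$P(k)$: The singular points of $Y_k$ are the $p_j$ with $j\geq k$. Moreover:
\begin{enumerate}
\item[(a)] A neighborhood of $Z_k$ in $Y_k$ is identified biholomorphically with a neighborhood of $Z_k$ in $Y$. There $\omega_k=\ddb\varphi$ off the toric divisors, where $\varphi$ is locally smooth modulo linear combinations of $\log|z|$ and $\log|w|$. At each $p_j$ with $j\geq k$, this smooth local potential is $c_1|y_1|^2+c_2|y_2|^2+O(|y|^4)$ up to a constant.
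\item[(b)] There is a compact irreducible curve $E_k\subset Y_k$ which is smooth away from $p_k$, meets $Z_k$ only at $p_k$, and agrees with $D_0$ in $K$ and with $D_k$ near $p_k$. The coordinates $z,w$ of (a) extend meromorphically to a neighborhood of $E_k\setminus\{o\}$, with no zeros or poles off $E_k\cup D_{k+1}$.
\end{enumerate}
Clearly $P(0)$ holds with $E_0=D_0$.

\begin{claim}\label{step}
Suppose $P(k)$ holds. Let $N$ be any small neighborhood of $D_{k+1}\cup D_{k+2}$, and let $B\subset N$ be any small ball around $p_k$. Then there is $(Y_{k+1},\omega_{k+1})$ with $\Ric>0$ which satisfies $P(k+1)$ and has the following properties.
\begin{enumerate}
\item It coincides with $(Y_k,\omega_k)$ outside $N$, and its metric is as close as we like to that of $Y_k$ outside $B$.
\item It contains a compact connected holomorphic curve $S_k$, disjoint from $Z_{k+1}$, with $\emptyset\neq\p S_k\subset K$, which meets the compact piece replacing $B$.
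\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim \ref{step}]
We rescale $z$ and $w$ so that $c_1=c_2=1$ at $p_k$. Subtracting a constant and a linear combination of $\log|z|$ and $\log|w|$, we make $\varphi$ smooth at $p_k$. By Lemma \ref{jet} we may then assume that $\varphi=|y|^2-|y|^4$ on a ball $B'\subset B$. We take $B'$ so small that Lemma \ref{model} applies on it, and we let $B''\subset B'$ be the ball of half the radius.

{\it The complex structure.} Draw an arc in $P$, close to the boundary, from the vertex $p_k$ to an interior point of the edge $D_{k+2}$. Let $\chi$ be a torus invariant cutoff function on $Y_k\setminus\{p_k\}$, supported in $N$, which changes from $0$ to $1$ across this arc. More precisely, we require the following:
\begin{itemize}
\item $\chi=1$ near $D_{k+1}\setminus\{p_k\}$, and $\chi=0$ near $E_k\setminus\{p_k\}$;
\item near $p_k$, $\chi$ is a function of $|y_1/y_2|$;
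\item the set $T=\operatorname{supp}d\chi\setminus B''$ is compact, and meets the toric divisors only at points of $D_{k+2}$ other than $p_{k+1}$ and $p_{k+2}$.
\end{itemize}
By \eqref{order}, $1/\theta$ is holomorphic near $T$. For small $t>0$ put
$$f=1+t/\theta .$$
Near $T$, use the action \eqref{action} to define $\psi_t(x)=f(x)^{\chi(x)}\cdot x$. This is a local diffeomorphism which tends to the identity as $t\to0$. It is holomorphic wherever $\chi$ is locally constant. Hence $\psi_t^*J$ extends by $J$ to a complex structure $J_t$ on $Y_k\setminus B''$, and $J_t\to J$ smoothly.

On $B'\setminus B''$, consider the map
\begin{equation}\label{iota}
\iota_t(x_1,x_2,\zeta)=(f^{1-\chi}x_1,\;f^{\chi}x_2,\;\zeta).
\end{equation}
It is regular along the toric divisors, since $fx_1=x_1+t/x_2$ and $fx_2=x_2+t/x_1$. It takes values in $V_t$, since $f\theta=\theta+t$. Near $T$ it is the composition of $\psi_t$ with the holomorphic map $(x_1,x_2,\zeta)\mapsto(fx_1,x_2,\zeta)$. So $\iota_t$ is a $J_t$-holomorphic, $\Gamma$-equivariant embedding which tends to the inclusion as $t\to0$. We define $Y_{k+1}$ by using $\iota_t$ to fill in $(Y_k\setminus B'',J_t)$ with the corresponding compact piece of the smooth surface $V_t/\Gamma$.

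{\it The metric.} Near $T$ we use the form $\ddb\varphi$ computed with respect to $J_t$, and elsewhere on $Y_k\setminus B''$ we keep $\omega_k$. This form is smooth across $D_{k+2}$. Indeed, $\log|z\circ\psi_t|$ and $\log|w\circ\psi_t|$ are $J_t$-pluriharmonic off $D_{k+2}$, and they differ from $\log|z|$ and $\log|w|$ by multiples of the smooth function $\chi\log|f|$. The form converges smoothly to $\omega_k$ as $t\to0$, and agrees with it outside a fixed compact set. It is therefore \K with $\Ric>0$ for small $t$.

On $B'\setminus B''$ we have $\Psi_t\circ\iota_t-\varphi\to0$ smoothly, where $\Psi_t$ is given by Lemma \ref{model}. So we can join these two potentials by a cutoff function and keep $\Ric>0$. This defines $\omega_{k+1}$ and proves (1).

{\it Verification of $P(k+1)$.} By \eqref{order}, near $Z_{k+1}\setminus\{p_{k+1}\}$ the function $f$ is holomorphic, and it equals $1$ on $Z_{k+1}\setminus\{p_{k+1}\}$. Also $\chi=1$ near $p_{k+1}$. Hence the map
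\begin{equation}\label{newchart}
x\mapsto f(x)^{\chi(x)-1}\cdot x
\end{equation}
is defined near $Z_{k+1}$, is $J_t$-holomorphic, and fixes $Z_{k+1}$ pointwise. It is biholomorphic on a smaller neighborhood, and we use it as the new identification in (a).

The map \eqref{newchart} changes $\log|z|$ and $\log|w|$ by multiples of $(\chi-1)\log|f|$, so $\varphi$ has the required form. The map is the identity near $p_{k+1}$. At $p_j$ with $j\geq k+2$ we have $f=1+O(|y|^4)$ by \eqref{order}. Thus the expansion in (a) is preserved.

Let $E_{k+1}$ be the union of $E_k\setminus B''$, $D_{k+1}\setminus B''$ and the smooth curve $\{\zeta=0\}=\{x_1x_2=t\}$ in $V_t/\Gamma$. The new coordinates \eqref{newchart} extend along it as follows.
\begin{itemize}
\item Near $D_{k+1}\setminus B''$ they are $z$ and $w$.
\item On $V_t/\Gamma$ they are Laurent monomials in $x_1$ and $\zeta$, by \eqref{iota}. Here $x_1\neq0$ near $\{\zeta=0\}$.
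\item Near $E_k\setminus(B''\cup\{o\})$ they are $z/f^n$ and $w/f$. By (b), $\theta$ is holomorphic there and vanishes exactly on $E_k$. So $f=(\theta+t)/\theta$ has no zeros or poles off $E_k$ in a small enough neighborhood.
\end{itemize}
This proves (b).

{\it The curve $S_k$.} Let $E'$ be the compact bordered curve obtained from $E_k$ by removing $B''$ and a small open disc around $o$ in the interior of $K$. A neighborhood of $E'$ is not affected by the change of complex structure. On it, $\theta$ is holomorphic and vanishes to order $h$ along $E'$, and nowhere else. For small $t$, the curve $\{\theta=-t\}$ in a thin tube around $E'$ is therefore an unramified $h$-sheeted cover of $E'$.

Over $B'\setminus B''$ we have $\chi=0$ and $f=0$ on this curve. So $\iota_t$ maps it onto the outer part of the disc
$$\{x_1=0,\ \zeta^h=-t\}/\Gamma\subset V_t/\Gamma .$$
Adding this disc closes up the curve on the side of $p_k$. Let $S_k$ be the component which contains the disc. It covers all of $E'$, so its boundary is nonempty and lies in $K$. It is disjoint from $Z_{k+1}$. This proves (2).
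\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Apply Claim \ref{step} for $k=0,1,2,\ldots$. At step $k$, choose $N$ so that it avoids $K$ and $S_0,\ldots,S_{k-1}$, lies outside $\mathcal A_{k-1}$, and meets no $\mathcal A_j$ other than $\mathcal A_k$ and $\mathcal A_{k+1}$. Choose $B$ disjoint from all the $\mathcal A_j$.

The region inside $\mathcal A_k$ is unchanged after step $k$, and it is then smooth. The union of these regions is a \K surface $(M,g)$ with $\Ric(g)>0$. Each $\mathcal A_k$ is modified at most twice, so by Claim \ref{step}(1) we may arrange that its two boundaries stay at distance at least $1/2$. Each $\mathcal A_k$ still separates a compact set from infinity. Hence $M$ is complete and noncompact.

Every $S_k$ persists in $M$ and has its boundary in $K$. By Claim \ref{step}(2), $S_k$ contains a point outside $\mathcal A_{k-1}$. Thus $\bigcup_kS_k$ is not relatively compact, and the theorem follows.
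\end{proof}

\end{document}
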